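\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Equilibrium states for maps with neutral center]{Equilibrium states and large deviations for partially hyperbolic maps with neutral center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exponentially mixing, volume preserving, partially hyperbolic diffeomorphisms whose derivative grows at most polynomially along the center.
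They include the ergodic automorphisms of tori and nilmanifolds, and the time-one maps of geodesic flows in negative curvature.
We prove that every H\"older perturbation of small oscillation of the geometric potential has a unique equilibrium state, with no condition along the center.
The proof compares the pressure with the large deviation functional of the volume, up to a logarithmic error.
Kifer's argument then gives large deviation estimates with a strictly convex rate function.
\end{abstract}

\maketitle

\section{Introduction}

We study the thermodynamic formalism of partially hyperbolic diffeomorphisms whose center is neutral, in the sense that the derivative grows at most polynomially along it.
The basic examples are the ergodic toral automorphisms with an eigenvalue on the unit circle, and the time-one maps of geodesic flows in negative curvature.
These maps are not expansive, each of their invariant measures has a zero Lyapunov exponent, and the Birkhoff sums of a H\"older function have in general unbounded distortion along the center.
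The known uniqueness theorems for their equilibrium states restrict the way the potential varies along the center.
They leave open whether an arbitrarily small H\"older perturbation of the potential can produce a phase transition.

We show that it cannot, for perturbations of the geometric potential of an exponentially mixing map.
Our starting point is the scheme used by Comman and Rivera-Letelier~\cite{CRL11} for Topological Collet--Eckmann rational maps.
There, two-sided bounds for partition functions identify the pressure with a large deviation functional, and uniqueness of equilibrium states makes this functional differentiable, so that Kifer's criterion~\cite{Kif90} applies.
In our setting the two-sided bounds lose a power of the time.
We prove that its exponent is proportional to the oscillation of the potential, and we use the identification of the pressure a second time, to obtain uniqueness itself.

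\subsection{Equilibrium states for maps with neutral center}
Throughout the paper $M$ is a closed connected Riemannian manifold, and $f : M \to M$ is a $C^\infty$ diffeomorphism preserving a probability measure~$m$ with smooth positive density.
We assume that there are constants $C > 0$, $\kappa > 1$, $s \ge 0$ and $\theta \in (0,1)$ for which the following hold.
\begin{itemize}
\item[(H1)] There is a continuous invariant splitting $TM = E^u \oplus E^{cs}$, with $E^u \neq \{0\}$, such that for every $n \ge 1$,
$$ \| Df^{-n}|_{E^u} \| \le C \kappa^{-n} \quad \text{and} \quad \| Df^n|_{E^{cs}} \| \le C n^s. $$
\item[(H2)] For all Lipschitz functions $a, b : M \to \R$ and every $n \ge 1$,
$$ \left| \int a \cdot b \circ f^n \, dm - \int a \, dm \int b \, dm \right| \le C \theta^n \| a \|_{\Lip} \| b \|_{\Lip}. $$
\end{itemize}
Here $\| a \|_{\Lip}$ is the sum of $\sup |a|$ and the Lipschitz constant of~$a$.
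The bundle $E^{cs}$ is not assumed to be integrable.
Put $J = |\det Df|_{E^u}|$; the function $- \log J$ is the \emph{geometric potential}.

The \emph{pressure} of a continuous function $\psi : M \to \R$ is
$$ P(f, \psi) = \sup \left\{ h_\mu(f) + \int \psi \, d\mu : \mu \text{ an invariant probability measure} \right\}, $$
and a measure attaining the supremum is an \emph{equilibrium state} for~$\psi$.
We write $\osc \psi = \sup \psi - \inf \psi$.

\begin{theoalph}\label{t:equilibria}
Suppose that $f$ satisfies (H1) and (H2).
Then there is $c > 0$ with the following property.
If $\alpha \in (0,1]$ and $\varphi : M \to \R$ is H\"older continuous with exponent~$\alpha$ and satisfies
\begin{equation}\label{e:range}
\osc \varphi < c \alpha,
\end{equation}
then there is a unique equilibrium state~$\mu_\varphi$ for $\varphi - \log J$.
This measure has full support and the Kolmogorov property.
\end{theoalph}

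Note that~\eqref{e:range} puts no bound on the H\"older constant of~$\varphi$.

\begin{coro}\label{c:examples}
Theorem~\ref{t:equilibria} applies to each of the following maps.
\begin{enumerate}
\item[1.] An ergodic automorphism of a torus or of a compact nilmanifold.
\item[2.] The translation $x\Gamma \mapsto \gamma x\Gamma$ of $G/\Gamma$, where $G$ is a connected noncompact simple Lie group with finite center, $\Gamma$ is a cocompact lattice, and $\Ad(\gamma)$ has an eigenvalue off the unit circle.
\item[3.] The time-one map of a $C^\infty$ contact Anosov flow, such as the geodesic flow of a closed manifold of negative curvature.
\end{enumerate}
In the first two cases, every $\varphi$ as in Theorem~\ref{t:equilibria} has itself a unique equilibrium state.
\end{coro}

Case~2 includes the time-one map of the frame flow of a closed hyperbolic manifold.

For transitive Anosov diffeomorphisms every H\"older potential has a unique equilibrium state; see~\cite{Bow74}.
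Spatzier and Visscher~\cite{SV18} proved uniqueness for certain frame flows and for automorphisms of the Heisenberg manifold, when the potential is constant on the center fibers.
Climenhaga, Pesin and Zelerowicz~\cite{CPZ20} proved it for transitive maps that are Lyapunov stable along~$E^{cs}$, when the Birkhoff sums have bounded distortion along the center-stable leaves.
Carrasco and Rodriguez-Hertz~\cite{CRH24} treated center isometries, for the geometric potential and for potentials constant along the center.
For an irreducible non-hyperbolic toral automorphism the center leaves are dense, so only the constants satisfy this last condition, and for them uniqueness is a theorem of Berg~\cite{Ber69}.
To our knowledge, uniqueness on an open set of H\"older potentials was not known for any non-hyperbolic toral automorphism.

The uniqueness theorems for potentials of small oscillation in~\cite{CFT19,Li26} concern systems whose relevant measures have nonzero center exponents.
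For contact Anosov flows, Tsujii's quasi-compactness theorem~\cite{Tsu10} suggests a perturbative approach to smooth potentials of small smooth norm.
No spectral gap is used here.

Theorem~\ref{t:equilibria} settles the uniqueness problem at high temperature only.
We do not know whether~\eqref{e:range} can be removed.

\subsection{Large deviations for the volume}
Let $\sM$ be the space of Borel probability measures on~$M$, with the weak$^*$ topology.
For a continuous function~$\varphi$ and $n \ge 1$ put
$$ S_n \varphi = \sum_{j=0}^{n-1} \varphi \circ f^j, \quad Z_n(\varphi) = \int e^{S_n \varphi} dm, \quad Q(\varphi) = P(f, \varphi - \log J). $$
Define $W_n : M \to \sM$ by $W_n(x) = \frac{1}{n} \sum_{j=0}^{n-1} \delta_{f^j(x)}$, and let $\Omega_n^\varphi$ be the image by~$W_n$ of the probability measure $Z_n(\varphi)^{-1} e^{S_n \varphi} m$.
For an invariant measure~$\mu$ put
$$ I(\mu) = \int \log J \, d\mu - h_\mu(f). $$

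\begin{theoalph}\label{t:LD}
Let $f$ and $\varphi$ be as in Theorem~\ref{t:equilibria}.
\begin{enumerate}
\item[1.] The function $Q : C(M) \to \R$ is Gateaux differentiable at~$\varphi$, with derivative~$\mu_\varphi$.
\item[2.] For every open neighborhood~$\sG$ of~$\mu_\varphi$ in~$\sM$, the sequence $\Omega_n^\varphi(\sM \setminus \sG)$ tends to zero exponentially fast.
\item[3.] With $\sG$ ranging over these neighborhoods,
$$ \inf_{\sG} \liminf_{n \to \infty} \frac{1}{n} \log m \{ W_n \in \sG \} = \inf_{\sG} \limsup_{n \to \infty} \frac{1}{n} \log m \{ W_n \in \sG \} = - I(\mu_\varphi). $$
\end{enumerate}
\end{theoalph}

\begin{coro}\label{c:level one}
Let $\chi$ be a nonconstant H\"older function with exponent~$\alpha$ and $\int \chi \, dm = 0$.
Put $t_0 = c\alpha / \osc \chi$ and $\Lambda(t) = Q(t\chi)$.
Then $\Lambda$ is of class~$C^1$ on $(-t_0, t_0)$, and $\Lambda'(0) = 0$.
Put $a_0 = \sup_{0 < t < t_0} \Lambda'(t)$.
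The function $\Lambda^*(a) = \sup_t (ta - \Lambda(t))$ is strictly convex on $(0, a_0)$, and for each $a$ in this interval,
\begin{equation}\label{e:level one}
\lim_{n \to \infty} \frac{1}{n} \log m \{ S_n \chi \ge na \} = - \Lambda^*(a).
\end{equation}
If $t \in (0, t_0)$ satisfies $\Lambda'(t) = a$, then the law of~$W_n$ under~$m$ conditioned on $\{ S_n \chi \ge na \}$ converges to the Dirac mass at~$\mu_{t\chi}$.
Finally, $a_0 > 0$ unless $\int |S_n \chi| \, dm = O(\log n)$.
\end{coro}

Exponential upper bounds and central limit theorems for such systems are due to Dolgopyat~\cite{Dol04}.
For ergodic group automorphisms, the level-2 large deviation principle follows from a weak form of specification~\cite{Yam09}.
What uniqueness adds is the strict convexity of the rate function and the identification of the conditioned statistics.

\subsection{A decoupling estimate}\label{ss:decoupling}
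Both theorems rest on the following estimate.
The bundle~$E^u$ is tangent to the unstable foliation, and $W^u(x,r)$ denotes the open ball of radius~$r$ about~$x$ in its leaf.
From now on we use an adapted metric, so that $\| Df^{-1}|_{E^u} \| \le \kappa^{-1}$ after decreasing $\kappa > 1$.
This changes $\log J$ by a coboundary and affects none of the statements above.
Put
$$ d_n(x,y) = \max_{0 \le j \le n} d(f^j(x), f^j(y)). $$
Given an integer $N \ge 1$, we say that a positive continuous function~$b$ is \emph{$N$-regular} if $b(y) \le 10\, b(x)$ whenever $d_N(x,y) \le 1/N$.
We say that it is \emph{$N$-regular along~$W^u$} if $b(y) \le 10\, b(x)$ whenever $y \in W^u(x, 1/N)$.

\begin{theoalph}\label{t:decoupling}
Suppose that $f$ satisfies (H1) and (H2).
There are $K > 0$ and $C_0 > 1$ such that the following holds for every large~$N$, with $g = \lceil K \log N \rceil$.
If $a$ is $N$-regular along~$W^u$ and $b$ is $N$-regular, then
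$$ C_0^{-1} \int a \, dm \int b \, dm \le \int a \cdot b \circ f^g \, dm \le C_0 \int a \, dm \int b \, dm. $$
\end{theoalph}

The functions~$a$ and~$b$ may be concentrated on exponentially thin sets, so this does not follow from a direct application of~(H2).
The proof is a version of the thickening argument of Margulis; see~\cite{KM96}.

Theorem~\ref{t:decoupling} takes the place of the bounded distortion and eventually onto properties in~\cite[Lemma~4.2]{CRL11}.
It shows that cutting an orbit of length~$n$ changes the partition function by at most a small power of~$n$.
If there were two ergodic equilibrium states, an orbit could pass from one to the other at about $n/\log n$ distinguishable times, and together these orbits would carry too much weight.
This is the energy--entropy argument for one-dimensional spin chains~\cite{SS81}.
Pavlov~\cite{Pav19} used it for expansive systems whose specification gaps and distortion are $o(\log n)$ along a subsequence.
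Both his argument and Bowen's~\cite{Bow74} need a lower bound for the weight of the orbits that are typical for an equilibrium state, and they derive it from expansivity.
We get it instead by applying the identity between pressure and large deviation functional to auxiliary potentials for the iterates of~$f$.

\subsection{Organization}
The background is collected in~\S\ref{s:preliminaries}, and Theorem~\ref{t:decoupling} is proved in~\S\ref{s:decoupling}.
In~\S\ref{ss:pressure} we compare the pressure with integrals against~$m$.
Theorem~\ref{t:equilibria} and Corollary~\ref{c:examples} are proved in~\S\ref{ss:uniqueness}, and Theorem~\ref{t:LD} and Corollary~\ref{c:level one} in~\S\ref{ss:LD}.

\section{Preliminaries}\label{s:preliminaries}

\subsection{Notation}
We write $A \lesssim B$ if $A \le CB$ for a constant~$C$ depending only on~$f$, $m$ and the metric, and $A \asymp B$ if $A \lesssim B \lesssim A$.
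Put $D = \dim M$, $k = \dim E^u$ and $J_n = \exp(S_n \log J)$.
The open balls for~$d$ and~$d_n$ are denoted by $B(x,r)$ and $B_n(x,r)$.
For small~$r$ we have $m(B(x,r)) \asymp r^D$.

\subsection{Thermodynamic formalism}\label{ss:formalism}
We use the following facts from~\cite[Chapter~9]{Wal82}.
The pressure $P(f,\psi)$ is the limit, as $r \to 0$, of the lower or the upper exponential growth rate of $\sup_E \sum_{x \in E} e^{S_n \psi(x)}$, where $E$ ranges over the sets that are $r$-separated for~$d_n$.
It is monotone and convex in~$\psi$, it is additive under direct products, and $P(f^p, S_p \psi) = p P(f, \psi)$.
Almost every ergodic component of an equilibrium state is an equilibrium state.

Since $f$ is $C^\infty$, its entropy function is upper semi-continuous~\cite{New89}.
Hence equilibrium states exist, and they are exactly the tangent functionals to the pressure~\cite[Theorem~9.15]{Wal82}.
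In particular the pressure is Gateaux differentiable at each potential having a unique equilibrium state, and that state is the derivative.

\subsection{The unstable foliation}
By (H1) the splitting is dominated.
The following consequences are classical; see~\cite{Pes04} and~\cite[Chapter~11]{BDV05}.
The unstable leaves are uniformly~$C^2$.
The function $\log J$ is H\"older continuous, with an exponent that we denote by $\xi \in (0,1]$.
In each foliation box, the conditional measures of~$m$ on the plaques have densities with respect to the leaf volume~$\lambda$ that are uniformly bounded above and below.

Let $d^u$ be the distance in the leaves.
For a Borel function $a \ge 0$ put
$$ A_r a(x) = r^{-k} \int_{W^u(x,r)} a \, d\lambda, \qquad \text{and let} \qquad \Delta_n(x,r) = f^{-n}(W^u(f^n(x), r)). $$
There is $r_0 > 0$ such that the following hold for all $x \in M$, $r \le r_0$ and $n \ge 0$.
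\begin{itemize}
\item[(U1)] $\lambda(W^u(x,r)) \asymp r^k$.
\item[(U2)] $\int A_r a \, dm \asymp \int a \, dm$ for every Borel function $a \ge 0$.
\item[(U3)] $\Delta_n(x,r) \subset W^u(x, \kappa^{-n} r) \cap B_n(x,r)$, and $\lambda(\Delta_n(x,r)) \asymp r^k / J_n(x)$.
\item[(U4)] $W^u(x,r) \cap B_n(x,r) \subset \Delta_n(x, 2r)$.
\end{itemize}
Property (U1) is clear.
For (U2), take finitely many foliation boxes such that each $W^u(x, r_0)$ lies in a plaque of one of them, and apply Fubini's theorem and (U1) in each plaque.
Property (U3) follows from backward contraction and the H\"older continuity of $\log J$.
For (U4), note that $d^u \le 2d$ for points at small leaf distance.
So if $d^u(f^j(x), f^j(y)) < 2r$ and $d(f^{j+1}(x), f^{j+1}(y)) < r$, then $d^u(f^{j+1}(x), f^{j+1}(y)) < 2r$, and we conclude by induction.

The next lemma replaces the center-stable holonomy.

\begin{lemm}\label{l:bracket}
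There is $C_1 \ge 1$ such that, reducing~$r_0$ if necessary, the following holds.
If $d(x,z) \le r \le r_0$, then there is $z' \in W^u(x, C_1 r)$ such that $d_n(z,z') \le C_1 n^s r$ for every $n \ge 1$.
\end{lemm}

\begin{proof}
By (H1) it suffices to join~$z$ to a point of~$W^u(x, C_1 r)$ by a $C^1$ curve tangent to~$E^{cs}$ of length $\lesssim r$.
Take a chart of uniform size and distortion, with values in $\R^k \times \R^{D-k}$ and centered at~$x$, with the following properties.
The local unstable leaf of~$x$ is the graph $\{ (p, G(p)) \}$ of a $\frac12$-Lipschitz map with $G(0) = 0$.
At each point~$y$ we have $E^{cs}(y) = \{ (L(y)v, v) \}$, where $L$ is continuous and $\| L \| \le \frac12$.
Write $z = (p_0, v_0)$, with $|p_0|, |v_0| \le \rho$ and $\rho \asymp r$.

Suppose first that $L$ is smooth.
For $|v| \le 2\rho$ let $p_v$ solve
$$ p_v'(t) = L(p_v(t), v_0 + tv) v, \qquad p_v(0) = p_0. $$
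Then $|p_v(t)| \le 2\rho$ for $t \in [0,1]$, so the continuous map $v \mapsto G(p_v(1)) - v_0$ sends the closed ball of radius~$2\rho$ to itself.
By Brouwer's theorem it has a fixed point~$v$, and $t \mapsto (p_v(t), v_0 + tv)$ is the desired curve.
In general we approximate~$L$ uniformly by smooth maps with the same bound, and pass to the limit in the integral form of the equation by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Proof of Theorem~\ref{t:decoupling}}\label{s:decoupling}
We first show that the averages of a regular function over nearby unstable discs are comparable.
This allows us to replace the function by a Lipschitz one.
Fix an integer $q \ge 2$ with $q > s + 1/\xi$, and put $C_2 = 2C_1 + 1$.

\begin{lemm}\label{l:discs}
Let $N$ be large, let $b$ be $N$-regular, and let $\eta \in [N^{-2q}, N^{-q}]$.
If $d(x,x') \le \eta$, then $A_\eta b(x) \lesssim A_{C_2 \eta} b(x')$.
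\end{lemm}

\begin{proof}
Put $\sigma = 1/N$.
Let $\{ z_i \}$ be a maximal subset of $W^u(x,\eta)$ such that $d^u(f^N(z_i), f^N(z_j)) \ge \sigma$ for $i \ne j$.
The discs $\Delta_N(z_i, \sigma)$ cover $W^u(x,\eta)$, so (U3) and the regularity of~$b$ give
\begin{equation}\label{e:cover}
\int_{W^u(x,\eta)} b \, d\lambda \lesssim \sum_i b(z_i) \sigma^k / J_N(z_i).
\end{equation}
By Lemma~\ref{l:bracket} there are points $z_i' \in W^u(x', 2C_1\eta)$ such that
$$ d_N(z_i, z_i') \le \tau := 2C_1 N^{s-q}. $$
For large~$N$ our choice of~$q$ gives $\tau \le \sigma/16$ and $N \tau^\xi \le 1$.
Therefore $b(z_i') \asymp b(z_i)$ and $J_N(z_i') \asymp J_N(z_i)$.

Since $\kappa^{-N} \le \eta$, the discs $\Delta_N(z_i', \sigma/16)$ are contained in $W^u(x', C_2\eta)$.
We claim that they are pairwise disjoint.
If the discs of indices $i \ne j$ meet, then $d_N(z_i', z_j') < \sigma/8$, so $d_N(z_i, z_j) < \sigma/4$.
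Also $d^u(z_i, z_j) < 2\eta < \sigma/4$.
By (U4) we get $z_j \in \Delta_N(z_i, \sigma/2)$, contrary to the choice of the~$z_i$.

By (U3), the integral of~$b$ over $\Delta_N(z_i', \sigma/16)$ is comparable to the $i$th term of~\eqref{e:cover}.
Summing over~$i$ proves the lemma.
\end{proof}

For small $\eta > 0$ put
$$ \Phi_\eta(x,y) = \eta^{-D} \max \{ 0, 1 - d(x,y)/\eta \}, \qquad M_\eta b(x) = \int \Phi_\eta(x,y) b(y) \, dm(y). $$
Note that $\int \Phi_\eta(x, \cdot) \, dm \asymp 1$ and $\| \Phi_\eta(x, \cdot) \|_{\Lip} \le 2\eta^{-D-1}$.

\begin{lemm}\label{l:smoothing}
Let $N$ be large and put $\eta = N^{-q-1}$.
If $a$ is $N$-regular along~$W^u$ and $b$ is $N$-regular, then
$$ \int a b \, dm \asymp \int a \cdot M_\eta b \, dm. $$
\end{lemm}

\begin{proof}
For $r \le 1/N$ we have $A_r(ab) \asymp a \cdot A_r b$, so (U2) gives $\int a \cdot A_r b \, dm \asymp \int ab \, dm$.
Putting $r = \eta/(4C_2)$, it is thus enough to prove that for every~$x$,
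$$ A_r b(x) \lesssim M_\eta b(x) \lesssim A_{2C_2\eta} b(x). $$

By (U2) we have $M_\eta b(x) \lesssim \eta^{-D} \int A_\eta(\one_{B(x,\eta)} b) \, dm$.
The integrand vanishes outside $B(x, 2\eta)$.
At a point~$y$ of this ball it is at most $2^k A_{2\eta} b(y)$, which is $\lesssim A_{2C_2\eta} b(x)$ by Lemma~\ref{l:discs}.
This proves the second inequality.

For $y \in B(x,r)$ the disc $W^u(y, C_2 r)$ lies in $B(x, \eta/2)$.
So Lemma~\ref{l:discs} gives
$$ A_r b(x) \lesssim A_{C_2 r} b(y) = A_{C_2 r}(\one_{B(x,\eta/2)} b)(y). $$
Integrating over $y \in B(x,r)$ and using (U2), we obtain
$$ \eta^D A_r b(x) \lesssim \int_{B(x,\eta/2)} b \, dm \le 2 \eta^D M_\eta b(x). \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:decoupling}]
Put
$$ \eta = N^{-q-1}, \qquad N' = \eta^{-D-3}, \qquad \eta' = (N')^{-q-1}. $$
All three are fixed powers of~$N$, so we can choose~$K$, depending only on $q$, $D$ and~$\theta$, such that
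\begin{equation}\label{e:choice of K}
\theta^g (\eta \eta')^{-D-1} \le 1/N.
\end{equation}
We may assume that $\int b \, dm = 1$.
Since $f^{-1}$ contracts the leaves, $a \circ f^{-g}$ is $N$-regular along~$W^u$.
So Lemma~\ref{l:smoothing} and the invariance of~$m$ give
\begin{equation}\label{e:first smoothing}
\int a \cdot b \circ f^g \, dm \asymp \int a \cdot (M_\eta b) \circ f^g \, dm.
\end{equation}

Put $b' = M_\eta b + \eta$.
Then $b' \ge \eta$, $\int b' dm \asymp 1$ and $\| b' \|_{\Lip} \le 3\eta^{-D-1}$.
If $d(x,y) \le 1/N'$, then $|b'(x) - b'(y)| \le 3\eta^2 \le b'(x)$.
For large~$N$ we have $g \le N'$, so $b' \circ f^g$ is $N'$-regular.
As $a$ is $N'$-regular along~$W^u$, a second application of Lemma~\ref{l:smoothing} gives
$$ \int a \cdot b' \circ f^g \, dm \asymp \int a \cdot M_{\eta'}(b' \circ f^g) \, dm. $$
By (H2) and~\eqref{e:choice of K}, for every~$x$ we have
$$ M_{\eta'}(b' \circ f^g)(x) = \int \Phi_{\eta'}(x, \cdot) \, dm \int b' dm + O(1/N) \asymp 1. $$
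Hence $\int a \cdot b' \circ f^g \, dm \asymp \int a \, dm$.
The constant term of~$b'$ contributes only $\eta \int a \, dm$ to the left side.
So for large~$N$ the right side of~\eqref{e:first smoothing} is also comparable to $\int a \, dm$.
\end{proof}

\section{Equilibrium states and large deviations}

\subsection{The pressure as a large deviation functional}\label{ss:pressure}
The first lemma identifies the pressure of each iterate of~$f$ with a large deviation functional of~$m$.
It is the counterpart of~\cite[Lemma~4.4]{CRL11}, and it follows from a volume estimate as in~\cite{BR75,Kif90}.

\begin{lemm}\label{l:functional}
For every integer $p \ge 1$ and every continuous function~$\psi$,
$$ \lim_{j \to \infty} \frac{1}{j} \log \int \exp \left( \sum_{i=0}^{j-1} \psi \circ f^{pi} \right) dm = P(f^p, \psi - \log J_p). $$
In particular $\frac1n \log Z_n(\psi) \to Q(\psi)$, and $Q(0) = 0$.
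\end{lemm}

\begin{proof}
The map~$f^p$ satisfies (H1), with unstable Jacobian~$J_p$, so we may assume that $p = 1$.
Let $\omega$ be a common modulus of continuity for~$\psi$ and $\log J$.
We claim that for $r \le r_0/4$, $n \ge 1$ and $B = B_n(x,r)$,
\begin{equation}\label{e:volume}
(r n^{-s})^D e^{-n\omega(r)} \lesssim J_n(x) m(B) \lesssim e^{n\omega(r)}.
\end{equation}

If $z \in W^u(y,r) \cap B$, then this intersection is contained in $\Delta_n(z, 4r)$ by~(U4).
So (U3) gives $A_r \one_B(y) \lesssim e^{n\omega(r)} / J_n(x)$ for every~$y$, and the upper bound follows from~(U2).

For the lower bound, let $y \in B(x, r/(2C_1 n^s))$.
By Lemma~\ref{l:bracket} there is $z \in W^u(y, r/2)$ with $d_n(x,z) \le r/2$.
Then $\Delta_n(z, r/2) \subset W^u(y,r) \cap B$, so $A_r \one_B(y) \gtrsim e^{-n\omega(r)} / J_n(x)$.
Integrating over these~$y$ and using (U2) proves the claim.

If $E$ is a maximal $r$-separated set for~$d_n$, then the balls $B_n(x,r)$, $x \in E$, cover~$M$, and the balls $B_n(x, r/2)$ are disjoint.
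By~\eqref{e:volume}, the ratio of $\int e^{S_n \psi} dm$ to $\sum_{x \in E} e^{S_n \psi(x)} / J_n(x)$ lies between $e^{-2n\omega(r) - o(n)}$ and $e^{2n\omega(r) + o(n)}$.
We conclude by letting $n \to \infty$ and then $r \to 0$.
\end{proof}

For the rest of \S\ref{ss:pressure} and in \S\ref{ss:uniqueness}, fix a H\"older function~$\varphi$ with exponent~$\alpha$ and H\"older constant~$|\varphi|_\alpha$.
Subtracting a constant, we assume that
$$ 0 \le \varphi \le \beta := \osc \varphi. $$
We abbreviate $Q = Q(\varphi)$ and $Z_l = Z_l(\varphi)$.
Since $Q(0) = 0$, we have $0 \le Q \le \beta$.
Each equilibrium state~$\mu$ for $\varphi - \log J$ therefore satisfies
\begin{equation}\label{e:defect}
I(\mu) = \int \varphi \, d\mu - Q \le \beta.
\end{equation}

Given a large integer~$n$, let $N$ be the least integer with $N^\alpha \ge n \max \{ 1, |\varphi|_\alpha \}$, and put $g = \lceil K \log N \rceil$.
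Then $N \ge n$ and
\begin{equation}\label{e:gap}
g = (K/\alpha) \log n + O(1).
\end{equation}
For $0 \le l \le n$, we call a positive function~$b$ \emph{$l$-admissible} if for all $x$ and~$y$,
$$ |\log b(x) - \log b(y)| \le 2 (N d_l(x,y))^\alpha. $$
Such a function is $N$-regular, because $e^2 < 10$.
Moreover, for $y \in W^u(x, 1/N)$ and $j \ge 0$,
\begin{equation}\label{e:past}
|\log b(f^{-l-j}(x)) - \log b(f^{-l-j}(y))| \le 2 \kappa^{-\alpha j}.
\end{equation}
In particular $b \circ f^{-l}$ is $N$-regular along~$W^u$.

For a nonempty compact set $Y \subset M$ put
$$ w_{Y,l}(x) = \exp \left( - (N d_l(x,Y))^\alpha \right). $$
For every $\varepsilon \ge 0$, the logarithms of $e^{S_l \varphi}$ and of $w_{Y,l} + \varepsilon$ each vary by at most $(N d_l(x,y))^\alpha$ between~$x$ and~$y$.
So these two functions and their product are $l$-admissible.
Note also that for $\rho > 0$,
\begin{equation}\label{e:tail}
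w_{Y,l}(x) \ge e^{-n\rho^\alpha} \quad \text{implies} \quad d_l(x,Y) \le \rho.
\end{equation}

\begin{lemm}\label{l:one block}
Let $n$ be large, let $0 \le l \le n$, and put $p = l + g$.
For every $l$-admissible function~$b$,
$$ \left| P(f^p, \log b - \log J_p) - \log \int b \, dm \right| \le \log C_0. $$
\end{lemm}

\begin{proof}
For $j \ge 1$ put $F_j = \prod_{i=0}^{j-1} b \circ f^{pi}$ and $a = F_j \circ f^{-p(j-1)-l}$.
By~\eqref{e:past}, for $y \in W^u(x, 1/N)$ we have
$$ |\log a(x) - \log a(y)| \le 2 \sum_{i \ge 0} \kappa^{-\alpha p i} \le \frac{2}{1 - \kappa^{-\alpha g}}. $$
For large~$n$ this is at most $\log 10$, so $a$ is $N$-regular along~$W^u$.
Since $\int F_{j+1} \, dm = \int a \cdot b \circ f^g \, dm$ and $\int a \, dm = \int F_j \, dm$, Theorem~\ref{t:decoupling} gives by induction
$$ C_0^{-j} \left( \int b \, dm \right)^j \le \int F_j \, dm \le C_0^j \left( \int b \, dm \right)^j. $$
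Now apply Lemma~\ref{l:functional} with $\psi = \log b$.
\end{proof}

\begin{lemm}\label{l:weights}
Let $n$ be large and let $1 \le l \le n$.
\begin{enumerate}
\item[1.] We have $|\log Z_l - lQ| \le \beta g + \log C_0$.
\item[2.] If $\mu$ is an equilibrium state for $\varphi - \log J$ and $Y$ is a compact set with $\mu(Y) \ge \frac12$, then
$$ \int e^{S_l \varphi} w_{Y,l} \, dm \gtrsim e^{lQ - 3\beta g}. $$
\end{enumerate}
\end{lemm}

\begin{proof}
Put $p = l + g$.

\partn{1}
We have $S_p \varphi - \beta g \le S_l \varphi \le S_p \varphi$.
So $P(f^p, S_l \varphi - \log J_p)$ lies between $pQ - \beta g$ and $pQ$, hence within $\beta g$ of~$lQ$.
The assertion follows from Lemma~\ref{l:one block} with $b = e^{S_l \varphi}$.

\partn{2}
Denote the integral by~$T$, and put
$$ \varepsilon = T/Z_l \in (0,1], \qquad b = e^{S_l \varphi} (w_{Y,l} + \varepsilon). $$
Then $b$ is $l$-admissible and $\int b \, dm = 2T$.
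Since $w_{Y,l} = 1$ on~$Y$,
$$ \int \log b \, d\mu \ge l \int \varphi \, d\mu + \tfrac12 \log \varepsilon. $$
The measure~$\mu$ is invariant by~$f^p$, with entropy $p h_\mu(f)$.
So Lemma~\ref{l:one block}, the definition of the pressure and~\eqref{e:defect} give
\begin{align*}
\log (2 C_0 T) & \ge \int \log b \, d\mu - p I(\mu) \\
& \ge lQ - g I(\mu) + \tfrac12 \log \varepsilon \\
& \ge lQ - \beta g + \tfrac12 \log T - \tfrac12 \log Z_l.
\end{align*}
Together with part~1 this yields $\log T \ge lQ - 3\beta g - \log(4C_0^3)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:equilibria} and its corollary}\label{ss:uniqueness}

\begin{proof}[Proof of Theorem~\ref{t:equilibria}]
Existence was recalled in~\S\ref{ss:formalism}.
In parts~1 and~2 we assume that $\beta < \alpha/(9K)$.
By~\eqref{e:gap}, this implies that
\begin{equation}\label{e:sublinear}
g e^{9\beta g} = o(n) \quad \text{as } n \to \infty.
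\end{equation}

\partn{1}
We prove uniqueness.
If it fails, there are two distinct ergodic equilibrium states~$\mu_1$ and~$\mu_2$.
Choose a continuous function~$\chi$ with $\int \chi \, d\mu_1 = -3$ and $\int \chi \, d\mu_2 = 3$.
Let $\rho > 0$ be such that $|\chi(x) - \chi(y)| \le 1$ whenever $d(x,y) \le \rho$.
By the ergodic theorem there is an integer $H \ge 1$ such that the compact sets
\begin{align*}
Y_1 & = \{ y : S_h \chi(f^{-h}(y)) \le -2h \text{ for every } h \ge H \}, \\
Y_2 & = \{ y : S_h \chi(y) \ge 2h \text{ for every } h \ge H \}
\end{align*}
satisfy $\mu_1(Y_1) \ge \frac12$ and $\mu_2(Y_2) \ge \frac12$.

Let $n$ be large.
For $1 \le i < n - g$ put $l = n - g - i$ and
$$ V_i = w_{f^{-i}(Y_1), i} \cdot w_{Y_2, l} \circ f^{i+g}. $$
Apply Theorem~\ref{t:decoupling} to
$$ a = \left( e^{S_i \varphi} w_{f^{-i}(Y_1), i} \right) \circ f^{-i} \quad \text{and} \quad b = e^{S_l \varphi} w_{Y_2, l}. $$
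Using $\varphi \ge 0$, part~2 of Lemma~\ref{l:weights} and $Q \le \beta$, we obtain
\begin{equation}\label{e:interface}
\int e^{S_n \varphi} V_i \, dm \ge \int a \cdot b \circ f^g \, dm \gtrsim e^{(n-g)Q - 6\beta g} \ge e^{nQ - 7\beta g}.
\end{equation}

Next we bound $\sum_i V_i(x)$ for a given~$x$.
Call $i$ \emph{active} if $V_i(x) \ge e^{-n\rho^\alpha}$.
In this case~\eqref{e:tail} gives points $y_1 \in Y_1$ and $y_2 \in Y_2$ such that
\begin{align*}
d(f^{i-j}(x), f^{-j}(y_1)) & \le \rho \quad \text{for } 0 \le j \le i, \\
d(f^{i+g+j}(x), f^j(y_2)) & \le \rho \quad \text{for } 0 \le j \le n - g - i.
\end{align*}
Suppose that $i < i'$ are both active and that $h = i' - i - g \ge H$.
The second inequality for~$i$ gives $S_h \chi(f^{i+g}(x)) \ge h$.
The first inequality for~$i'$ gives $S_h \chi(f^{i+g}(x)) \le -h$, which is absurd.
So at most $g + H$ indices are active, and for large~$n$,
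$$ \sum_i V_i(x) \le g + H + n e^{-n\rho^\alpha} \le 2g. $$
Summing~\eqref{e:interface} over~$i$ and using part~1 of Lemma~\ref{l:weights}, we get
$$ (n - g - 1) e^{nQ - 7\beta g} \lesssim g Z_n \lesssim g e^{nQ + \beta g}. $$
This contradicts~\eqref{e:sublinear}.

\partn{2}
We prove that the support~$Y$ of~$\mu_\varphi$ is all of~$M$.
Otherwise there are $\rho > 0$ and a closed ball~$B$ of positive radius at distance greater than~$2\rho$ from~$Y$.
For $1 \le i < n - 2g$ put $l = n - 2g - i$ and
$$ V_i = w_{Y,i} \cdot w_{B,0} \circ f^{i+g} \cdot w_{Y,l} \circ f^{i+2g}. $$
By~\eqref{e:past}, for large~$n$ both functions
$$ a_1 = (e^{S_i \varphi} w_{Y,i}) \circ f^{-i} \quad \text{and} \quad a_2 = a_1 \circ f^{-g} \cdot w_{B,0} $$
are $N$-regular along~$W^u$.
Theorem~\ref{t:decoupling} gives $\int a_2 \, dm \gtrsim m(B) \int a_1 \, dm$.
Applying it again, together with part~2 of Lemma~\ref{l:weights}, we obtain
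$$ \int e^{S_n \varphi} V_i \, dm \ge \int a_2 \cdot (e^{S_l \varphi} w_{Y,l}) \circ f^g \, dm \gtrsim m(B) e^{nQ - 8\beta g}. $$
Define the active indices at~$x$ as before.
If $i$ and~$i'$ are active and $i' \ge i + g$, then $f^{i'+g}(x)$ is within~$\rho$ of~$B$, and also of the invariant set~$Y$.
This is impossible, so $\sum_i V_i \le 2g$ for large~$n$.
As in part~1 we get $m(B)(n - 2g - 1) \lesssim g e^{9\beta g}$, contrary to~\eqref{e:sublinear}.

\partn{3}
For the Kolmogorov property we use an argument of Ledrappier~\cite{Led77}.
The map $f \times f$ satisfies (H1).
It satisfies (H2) for $m \times m$, as one sees by applying (H2) to one variable at a time.
Let $K'$ be its constant in Theorem~\ref{t:decoupling}, and put
$$ c = \min \{ 1/(9K), 1/(18K') \}. $$
Assume~\eqref{e:range}, and put $\psi = \varphi - \log J$.
By part~1 applied to $f \times f$, the measure $\mu_\varphi \times \mu_\varphi$ is the only equilibrium state for $(x,y) \mapsto \psi(x) + \psi(y)$.

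Let $\nu$ be the relatively independent self-joining of~$\mu_\varphi$ over its Pinsker factor.
This factor has zero entropy, so $\nu$ has entropy $2h_{\mu_\varphi}(f)$.
Thus $\nu$ is also an equilibrium state, and $\nu = \mu_\varphi \times \mu_\varphi$.
Every set~$A$ in the Pinsker $\sigma$-algebra therefore satisfies $\mu_\varphi(A) = \nu(A \times A) = \mu_\varphi(A)^2$.
So this $\sigma$-algebra is trivial, which is the Kolmogorov property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
In the first two cases the derivative of~$f$ is a constant matrix in a right-invariant frame.
This matrix has an eigenvalue of modulus greater than one, by Kronecker's theorem in case~1, and because $\det \Ad(\gamma) = 1$ in case~2.
Its generalized eigenspaces give (H1), with $J$ constant.
In case~3, $E^{cs}$ is the sum of the stable and flow directions, and (H1) holds with $s = 0$.

Exponential mixing for H\"older functions is proved in~\cite{Lin82} for tori, in~\cite{GS14} for nilmanifolds, and in~\cite{Liv04} for contact Anosov flows.
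In case~2, the correlations of smooth functions under an element $\gamma' \in G$ are bounded by a negative power of $\| \Ad(\gamma') \|$ times a product of Sobolev norms; see~\cite[\S2.4]{KM96}.
Since $\| \Ad(\gamma^n) \|$ grows exponentially, (H2) follows by mollification.
\end{proof}

\subsection{Proof of Theorem~\ref{t:LD} and its corollary}\label{ss:LD}
With uniqueness in hand, we follow Kifer's argument~\cite{Kif90} as it is used in~\cite[\S3]{CRL11}.

\begin{proof}[Proof of Theorem~\ref{t:LD}]
Part~1 follows from Theorem~\ref{t:equilibria} and~\S\ref{ss:formalism}.

Let $\psi$ be continuous, let $\varepsilon > 0$, and put $a = \int \psi \, d\mu_\varphi + \varepsilon$.
By part~1 there is $t > 0$ with $Q(\varphi + t\psi) - Q(\varphi) < ta$.
Chebyshev's inequality gives
$$ \Omega_n^\varphi \left\{ \nu : \int \psi \, d\nu \ge a \right\} \le e^{-nta} \frac{Z_n(\varphi + t\psi)}{Z_n(\varphi)}, $$
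and the right side decays exponentially by Lemma~\ref{l:functional}.
The complement of a neighborhood of~$\mu_\varphi$ is covered by finitely many sets of this form, which proves part~2.

For part~3, let $\sG$ be an open neighborhood of~$\mu_\varphi$ on which $|\int \varphi \, d\nu - \int \varphi \, d\mu_\varphi| < \varepsilon$.
We have
$$ m \{ W_n \in \sG \} = Z_n(\varphi) \int_{\sG} \exp \left( -n \int \varphi \, d\nu \right) d\Omega_n^\varphi(\nu), $$
and $\Omega_n^\varphi(\sG) \to 1$.
So the lower and upper limits of $\frac1n \log m \{ W_n \in \sG \}$ are within~$\varepsilon$ of $Q(\varphi) - \int \varphi \, d\mu_\varphi = -I(\mu_\varphi)$.
As these limits are monotone in~$\sG$, part~3 follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:level one}]
By Theorem~\ref{t:LD} the convex function~$\Lambda$ is differentiable, hence~$C^1$, on $(-t_0, t_0)$, with $\Lambda'(t) = \int \chi \, d\mu_{t\chi}$.
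Jensen's inequality and Lemma~\ref{l:functional} give $\Lambda \ge 0 = \Lambda(0)$, so $\Lambda'(0) = 0$.
Thus each $a \in (0, a_0)$ equals $\Lambda'(t)$ for some $t \in (0, t_0)$, and then
$$ \Lambda^*(a) = ta - \Lambda(t) = I(\mu_{t\chi}). $$
If $\Lambda^*$ were affine near~$a$, its slope would be~$t$, and every point near~$a$ would be a subgradient of~$\Lambda$ at~$t$.
So $\Lambda^*$ is strictly convex on $(0, a_0)$.

For every Borel set $\sG \subset \sM$ we have
\begin{equation}\label{e:Chebyshev}
m \{ S_n \chi \ge na, \ W_n \notin \sG \} \le e^{-nta} Z_n(t\chi) \, \Omega_n^{t\chi}(\sM \setminus \sG).
\end{equation}
Taking $\sG = \emptyset$ gives the upper bound in~\eqref{e:level one}.
For the lower bound, let $a' \in (a, a_0)$, and let $t' \in (0, t_0)$ satisfy $\Lambda'(t') = a'$.
The set $\{ \nu : \int \chi \, d\nu > a \}$ is an open neighborhood of~$\mu_{t'\chi}$.
By part~3 of Theorem~\ref{t:LD}, the lower limit in~\eqref{e:level one} is at least $-\Lambda^*(a')$.
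We let $a'$ decrease to~$a$ and use the continuity of~$\Lambda^*$ on $(0, a_0)$.

If $\sG$ is an open neighborhood of~$\mu_{t\chi}$, then by~\eqref{e:level one} and part~2 of Theorem~\ref{t:LD}, the right side of~\eqref{e:Chebyshev} is exponentially smaller than $m \{ S_n \chi \ge na \}$.
This proves the convergence of the conditioned laws.

Finally, suppose that $a_0 = 0$, and fix $t \in (0, t_0)$.
Then $\Lambda(t) = 0$, so part~1 of Lemma~\ref{l:weights} and~\eqref{e:gap} give $\log Z_n(t\chi) = O(\log n)$.
Since $S_n \chi$ has mean zero, Jensen's inequality yields
$$ \frac{t}{2} \int |S_n \chi| \, dm = t \int \max \{ S_n \chi, 0 \} \, dm \le \log (1 + Z_n(t\chi)) = O(\log n). \qedhere $$
\end{proof}

\end{document}
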